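\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Id}{Id}

\title{Onsager's conjecture with a single singular point}
\author{Claude}
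\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\beta$-model of turbulence predicts that a dissipative $\theta$-H\"older flow is singular on a set of dimension $2+3\theta$. De Rosa and Haffter proved that this number bounds from below the dimension of the spatial singular set of a non-conservative Euler flow, provided the gradient blows up at a controlled rate near that set. We show that without this proviso there is no positive lower bound. For every $\theta<1/3$ and every positive $C^1$ energy profile we construct a $C^\theta$ weak solution on $\T^3$ which has that energy and is smooth in space outside the graph of a continuous curve. Thus one singular point at each time, the least possible number, suffices for anomalous dissipation in the whole range of Onsager's conjecture. Such solutions approximate every H\"older continuous Euler flow, and they give non-uniqueness of dissipative solutions from data with one singular point.
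\end{abstract}

\maketitle

\noindent\textbf{MSC (2020):} 35Q31 - 35D30 - 76F05 - 28A80.

\section{Introduction}

The subject of this paper is the incompressible Euler system
\begin{equation}\label{E}
\left\{\begin{array}{l}
\partial_t v+\dv (v\otimes v)+\nabla p=0\\
\dv v=0
\end{array}\right.
\end{equation}
on $\T^3\times[0,T]$, where $\T^3=\R^3/\Z^3$. By a weak solution we mean a square integrable velocity $v$ which satisfies \eqref{E} in the sense of distributions, for some pressure $p$. Its kinetic energy is
$$
e_v(t):=\frac12\int_{\T^3}|v(x,t)|^2\,dx .
$$
Onsager \cite{Ons} predicted that $\theta$-H\"older solutions conserve $e_v$ when $\theta>1/3$ and may dissipate it when $\theta<1/3$. Constantin, E and Titi \cite{CET94} proved the first half. The second was proved by Isett \cite{Is18}, with the convex integration method introduced by De Lellis and Sz\'ekelyhidi \cite{DS13}. Solutions with a prescribed energy were then obtained in \cite{BDSV19}.

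Onsager's conjecture says how rough a dissipative flow must be, but not on how large a set. The latter question comes from intermittency. In the $\beta$-model of Frisch, Sulem and Nelkin \cite{FSN78}, velocity increments of size $\ell^\theta$ go together with a singular set of dimension $2+3\theta$. After the works \cite{CKS97,Sh09} on singular sets of integer dimension, De Rosa and Haffter \cite{DH23} turned this prediction into a theorem. Suppose that $v$ is a $\theta$-H\"older weak solution, that $v(t)$ is $C^1$ outside a closed set $S_t\subset\T^3$, and that
\begin{equation}\label{blowup}
|\nabla v(x,t)|\le C(t)\dist(x,S_t)^{-\kappa},\qquad C\in L^3((0,T)).
\end{equation}
If $\kappa\le1-\theta$ and the sets $S_t$ have upper Minkowski dimension less than $2+3\theta$, uniformly in time, then $v$ conserves the energy. Larger values of $\kappa$ are allowed for smaller sets, up to $\kappa<3(1-\theta)/(1-3\theta)$ for sets of dimension zero.

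Hypothesis \eqref{blowup} is not part of the $\beta$-model, as is pointed out in \cite{DH23}, and it is natural to try to remove it. De Rosa and Isett \cite{DI24} did so for sets whose coverings are stable in time, and De Rosa, Drivas, Inversi and Isett \cite{DDII} obtained bounds on the Hausdorff dimension of the dissipation. Both works measure the size of a set in space-time. They leave open whether the singular set must be large \emph{at some fixed time}.

On the constructive side, one can confine the support of a H\"older solution to a given open set \cite{IO16,EPP}, confine its singular times to a set of dimension less than one \cite{DH22}, or produce intermittency in the Besov scale \cite{NV23}. None of these constructions gives a spatial singular set of measure zero at every time. In particular, the solutions of \cite{DH22} are smooth at almost every time, but dissipate only at the remaining times, where $S_t$ is not controlled.

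We show that the fractal Onsager conjecture fails completely without \eqref{blowup}. Given a continuous curve $X:[0,T]\to\T^3$ and $1\le k\le\infty$, we say that $v$ is \emph{$C^k$ off $X$} if its spatial derivatives up to order $k$ exist and are continuous on the set $\{(x,t):x\ne X(t)\}$. If $v$ is a H\"older weak solution, interior regularity for the pressure shows that $\nabla p$ and $\partial_tv$ are then continuous on this set too, so that \eqref{E} holds there classically.

\begin{theorem}\label{thm:main}
Let $\theta\in(0,1/3)$, $T>0$, and let $e\in C^1([0,T])$ be positive.
\begin{enumerate}[label=(\roman*)]
\item There are a continuous curve $X$ and a weak solution $v\in C^\theta(\T^3\times[0,T])$ of \eqref{E} such that $v$ is $C^\infty$ off $X$ and $e_v=e$.
\item For every finite $k$ there are a H\"older continuous curve $X$ and a weak solution $v\in C^\theta(\T^3\times[0,T])$ such that $v$ is $C^k$ off $X$, $e_v=e$, and
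$$
|\nabla v(x,t)|\le C\dist(x,X(t))^{-\kappa}
$$
for some finite $C$ and $\kappa$.
\end{enumerate}
In both cases, if $e'<0$, then the singular set of $v(t)$ is exactly $\{X(t)\}$ for every $t\in[0,T)$.
\end{theorem}

Part (i) strengthens the theorems of \cite{Is18,BDSV19}, and it is optimal in two respects. The exponent cannot exceed $1/3$ by \cite{CET94}. The number of singular points cannot be lowered, because a continuous solution which is Lipschitz at each time conserves the energy (Lemma \ref{l:one}). Part (ii) shows that the theorem of \cite{DH23} needs an upper bound on $\kappa$ even for sets of dimension zero.

Solutions of this kind are dense among all H\"older continuous Euler flows.

\begin{theorem}\label{thm:dense}
Let $0<\theta<\theta'<1/3$ and let $U\in C^{\theta'}(\T^3\times[0,T])$ be a weak solution of \eqref{E}. Then $U$ is the limit in $C^\theta(\T^3\times[0,T])$ of weak solutions $v$, each of which is $C^\infty$ off a continuous curve. If $e_U$ is non-increasing, they can be chosen with $e_v\in C^1$ and $e_v'<0$.
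\end{theorem}

The construction is causal in time, and this has a consequence for the Cauchy problem.

\begin{corollary}\label{cor}
For every $\theta<1/3$ there is an initial datum in $C^\theta(\T^3)$, smooth outside one point, from which there start infinitely many weak solutions in $C^\theta(\T^3\times[0,T])$ with strictly decreasing energy. All of them are $C^\infty$ off the same continuous curve.
\end{corollary}

For a smooth datum this is excluded by weak-strong uniqueness. Non-uniqueness of admissible $C^\theta$ solutions holds for an $L^2$-dense set of data by \cite{DRS21}, without a bound on their singular set. Planar data with a point singularity were treated in \cite{Me23}, in a class of discontinuous solutions.

We do not claim that our solutions satisfy the local energy inequality, nor that they are $C^\infty$ in time off the curve. The exponents which the proof gives in Theorem \ref{thm:main}(ii) are not optimised.

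\section{Preliminaries}\label{sec:prelim}

Fields on $\T^3$ are identified with their periodic extensions. We denote by $B(x,r)$ the closed ball in $\T^3$, so that $B(x,1)=\T^3$, and by $\|F\|_N$ the supremum in time of the $C^N(\T^3)$ norm. A field is called \emph{smooth} if it is continuous in time with values in $C^\infty(\T^3)$. Smooth velocities are in addition required to be $C^1$ in time and divergence-free. We write $(\dv M)_i=\partial_lM_{il}$ and $y\odot z=y\otimes z+z\otimes y$. With $\PP$ the Leray projector, we set
$$
\cE(v):=\partial_tv+\PP\dv(v\otimes v).
$$

\subsection*{Parameters}
Fix $\beta\in(0,1/3)$ and $b\in(1,11/10]$ with $1-\beta-2\beta b>0$. Then fix $\eps>0$ and $\alpha\ge0$ with
\begin{equation}\label{par}
10\eps\le(b-1)\min\{\beta,\,1-\beta-2\beta b\},\qquad \alpha\le\eps/100 .
\end{equation}
In particular $\eps\le\beta/100$. For a large number $a$ and $q\ge0$ let
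$$
\lambda_q=a^{b^q},\quad \delta_q=\lambda_q^{-2\beta},\quad A_q=\delta_q^{1/2}\lambda_q,\quad \sigma_q=\lambda_q^{\eps},\quad \ell_q=\frac1{\sigma_q\lambda_q},\quad \tau_q=\frac1{\sigma_q^3A_q}.
$$
The sequence $\delta_{q+1}A_q=\lambda_q^{1-\beta-2\beta b}$ is increasing and larger than $1$, and \eqref{par} gives
\begin{equation}\label{gain}
\max\Big\{\frac{\lambda_q}{\lambda_{q+1}},\ \frac{\delta_{q+1}}{\delta_q},\ \frac{\tau_{q+1}}{\tau_q},\ \frac{\delta_{q+1}^{1/2}A_q}{\lambda_{q+1}\delta_{q+2}}\Big\}\le\sigma_q^{-10}.
\end{equation}
Indeed, the last quotient equals $\lambda_q^{-(b-1)(1-\beta-2\beta b)}$. Fix an integer $J$ with $\beta b^J\ge31$. Let $m_q=100\lambda_q^{\alpha(b-1)}$ and define the radii
$$
r_q=1\ \ (q\le J),\qquad r_{q+1}=\frac{r_q}{m_q}\ \ (q\ge J),\qquad d_q=\frac{r_q}{10m_q},\qquad \rho_q=\frac{d_q}{\log\lambda_q}.
$$
Thus $r_q=100^{J-q}(\lambda_J/\lambda_q)^\alpha$ for $q\ge J$, and $d_q\le r_{q+1}/10$ for all $q$. Since $100^q$ is bounded by a power of $\log\lambda_q$, for large $a$ we have
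\begin{equation}\label{radii}
m_q\le d_q^{-1}\le\rho_q^{-1}\le\lambda_q^{\alpha b}(\log\lambda_q)^C\le\sigma_q^{1/10}.
\end{equation}

\subsection*{Constants}
Constants implied by $\lesssim$ may depend on $\beta,b,\eps,\alpha$, on the number of derivatives taken, and on the constants $C_N$ in \eqref{init1} below. They never depend on $a$, $q$, $T$ or on the particular fields. We write
$$
F=O_s(A)\qquad\text{if}\qquad\|\nabla^NF\|_0\lesssim As^{-N}\quad\text{for every }N\ge0 .
$$
Finitely many times we enlarge $a$, in order to absorb a constant into a power of $\sigma_q$.

\subsection*{The curve}
Choose a smooth $1$-periodic curve $\gamma_q:\R\to\R^3$ with $|\gamma_q|\le4$ and $|\gamma_q'|\lesssim m_q^3$, which passes within $1/(100m_q)$ of every point of the ball of radius $4$. Set
$$
X_q(t)=\sum_{j<q}r_j\gamma_j(t/\tau_j),\qquad X=\lim_{q\to\infty}X_q ,
$$
and use the same symbols for the projections to $\T^3$. The curve $X$ is continuous, and $|X-X_q|\le5r_q$ for $q\ge J$. If $\alpha>0$, the $j$-th term has size at most $C(a)\lambda_j^{-\alpha}$ and derivative at most $\lambda_j^2$, so $X\in C^{\alpha/3}$. By \eqref{gain} and \eqref{radii},
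\begin{equation}\label{speed}
\|X_{q+1}'\|_0\le\sigma_q^{1/2}\tau_q^{-1},\qquad \tau_q(1+\|X_q'\|_0)\lesssim\sigma_q^{-3}.
\end{equation}

\subsection*{Mollification}
Let $\phi$ be a real Schwartz function whose Fourier transform equals $1$ near the origin and is supported in the unit ball, and let $\phi_s=s^{-3}\phi(\cdot/s)$. Let $\vartheta$ be a smooth cut-off, compactly supported in the open unit ball and equal to $1$ on the ball of radius $1/2$. The kernel $\varphi_q=\phi_{\ell_q}\vartheta(\cdot/\rho_q)$ is supported in the ball of radius $\rho_q$, and for all $N,L\ge0$
\begin{equation}\label{moll}
\|\nabla^N\varphi_q\|_{L^1}\lesssim\ell_q^{-N},\qquad\|F-\varphi_q*F\|_N\lesssim\ell_q^L\|F\|_{N+L}.
\end{equation}
The second bound holds for $\phi_{\ell_q}$ by Taylor's formula. It passes to $\varphi_q$ because $\|\phi_{\ell_q}-\varphi_q\|_{L^1}\lesssim(\ell_q/\rho_q)^{2L}\le\ell_q^L$.

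\subsection*{Singular integrals}
Let $\Delta^{-1}$ be the inverse Laplacian, set to zero on constants. The symmetric matrix $\cR f:=\Delta^{-1}(\nabla f+\nabla f^T)$ satisfies $\PP\dv\cR f=\PP f$ whenever $f$ has zero mean. For $q\ge J$ let $\eta_q\ge0$ be a standard radial mollifier at scale $\rho_q$. For $q<J$ let $\eta_q=0$. Set $\Pi_qF=F-\eta_q*F$.

\begin{lemma}\label{l:sing}
Let $\mathcal T=P(\nabla)\Delta^{-1}$, with $P$ a homogeneous polynomial of degree $1$ or $2$.
\begin{enumerate}[label=(\roman*)]
\item If $F=O_s(A)$ and $1\le s^{-1}\le\lambda_q^2$, then $\mathcal TF=O_s(\sigma_qA)$.
\item If $q\ge J$, then $\Pi_q\mathcal TF$ is supported within distance $\rho_q$ of $\supp F$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Schauder's estimates $\mathcal T$ is bounded on $C^{\eps/2}$, and $s^{-\eps/2}\le\sigma_q$. This gives (i). Outside $\supp F$ the function $\mathcal TF$ is harmonic, so (ii) is the mean value property.
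\end{proof}

\subsection*{Mikado flows}
We use the building blocks of Daneri and Sz\'ekelyhidi \cite[Section 2]{DS17}; see also \cite{Is18}.

\begin{lemma}\label{l:mikado}
There are a finite set $\Lambda\subset\Z^3\setminus\{0\}$, smooth functions $\Gamma_\xi$ defined on the symmetric matrices near $\Id$, and functions $\psi_\xi\in C^\infty(\T^3)$ with pairwise disjoint supports, such that
$$
\sum_{\xi\in\Lambda}\Gamma_\xi(R)^2\,\xi\otimes\xi=R,\qquad\xi\cdot\nabla\psi_\xi=0,\qquad\int_{\T^3}\psi_\xi=0,\qquad\int_{\T^3}\psi_\xi^2=1 .
$$
\end{lemma}
In particular $\psi_\xi\xi=\curl V_\xi$ for some smooth periodic $V_\xi$ with zero mean.

\section{Some remarks and proofs of the main results}\label{sec:remarks}

\subsection*{One point is necessary}
The following is the usual relative energy computation.

\begin{lemma}\label{l:one}
Let $v\in C^0([0,T];L^2(\T^3))$ be a weak solution. If $v(s)$ is Lipschitz, then $e_v(t)\ge e_v(s)+o(|t-s|)$ as $t\to s$. Hence $v(s)$ is not Lipschitz if $s<T$ and $e_v'(s)<0$. Moreover, $e_v$ is constant if $v(s)$ is Lipschitz for every $s$.
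\end{lemma}
\begin{proof}
Testing the equation with $v(s)$ gives
$$
e_v(t)-e_v(s)\ge\int_{\T^3}v(s)\cdot(v(t)-v(s))\,dx=\int_s^t\!\int_{\T^3}v\otimes v:\nabla v(s)\,dx\,dt' .
$$
The inner integral is continuous in $t'$ and vanishes at $t'=s$, which proves the first claim. If it holds for every $s$, the right Dini derivatives of the continuous function $e_v$ are non-negative and the left ones are non-positive. So $e_v$ is both non-decreasing and non-increasing.
\end{proof}

\subsection*{The curve must be rough}
By \cite[Theorem 1.1]{DDII}, the local energy defect of a $C^\theta$ solution lies locally in $B^{-s}_{\infty,\infty}$, with $s=(1-3\theta)/(1-\theta)$. For our solutions it is supported on the graph of $X$. It would therefore vanish if $X$ were H\"older continuous with an exponent larger than $s/3$. So there is no conflict with \cite{DI24,DDII}: the graph is large in space-time, although each of its time slices is a point.

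\subsection*{Outline of the construction}
This description is only meant as a guide. At stage $q$ the Reynolds stress is supported in the moving ball $B(X_q(t),r_q)$. A smaller ball, centred at $X_{q+1}(t)$, scans it in less than one turnover time. We let the stress accumulate along the fluid trajectories, and discharge it when the small ball passes. In this way the stress is moved into the small ball, where Mikado flows cancel it.

The main difficulty is that the equation has to hold exactly away from the curve, while the pressure is non-local. We therefore truncate every singular integral. The tails, together with the mollification errors, form a global error $\Theta$ which is small and very regular. A second corrector removes any prescribed global error $G$ of this kind. This is possible because every fluid particle meets the small ball before it has been appreciably stretched, although the velocity is not Lipschitz. Finally we close the loop by solving $G=\Theta$.

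Several ingredients have antecedents. The Mikado step, and the use of potentials for the correctors, follow \cite{Is18,BDSV19}. Iterating a linearised corrector within a single stage, in place of gluing, is the idea of the Newton--Nash scheme of Giri and Radu \cite{GR24}; see also the temporal correctors of \cite{CL22}. Building blocks which sweep the domain appear in \cite{BCK}. Making every trajectory cross a control region is the principle behind the controllability of the Euler equations \cite{Co96,Gl00}. Distributing the frequencies of $G$ among the stages, and then solving a fixed point problem for $G$, is modelled on H\"ormander's form of the Nash--Moser method \cite{Ho85}.

\subsection*{Proofs of the main results}
All of them follow from the next proposition, which is proved in Section \ref{sec:prop}.

\begin{proposition}\label{p:main}
Fix the parameters as in \eqref{par}, and constants $(C_N)_{N\ge0}$. The following holds for all sufficiently large $a$. Let $T\le\lambda_0$ and $e\in C^1([0,T])$. Let $v_0$ be a smooth velocity and $R_0$ a smooth symmetric matrix field with $\cE(v_0)=\PP\dv R_0$. Assume that
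\begin{gather}
\|v_0\|_N+\|R_0\|_N\le C_N\lambda_0^N\ \ (N\ge0),\qquad\|\nabla v_0\|_0\le A_0,\qquad\|R_0\|_0\le\sigma_0^{-4}\delta_1,\label{init1}\\
\sigma_0^{-2}\delta_1\le e-e_{v_0}\le\sigma_0^{-1}\delta_1,\qquad|e'|\le\delta_1A_0 .\label{init2}
\end{gather}
Then there is a continuous weak solution $v$ of \eqref{E} with $e_v=e$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $\theta<\beta$ we have $\sup_t\|v(t)-v_0(t)\|_{C^\theta}\le C(\theta)\lambda_1^{\theta-\beta}$, with $C(\theta)$ independent of $a$.
\item $v$ is $C^k$ off $X$ whenever $10\alpha k\le\beta$. In particular, it is $C^\infty$ off $X$ if $\alpha=0$.
\item If $\alpha>0$, then $|\nabla v(x,t)|\le C(a)\dist(x,X(t))^{-b/\alpha}$.
\end{enumerate}
If countably many such profiles $e$ agree on an interval $[0,t_1]$, $t_1>0$, then the corresponding solutions can be chosen to agree on $[0,t_1]$.
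\end{proposition}

We also recall that a bound for a weak solution in $L^\infty_tC^\theta_x$ gives a bound in $C^\theta(\T^3\times[0,T])$. Indeed, the pressure is bounded in $L^\infty_tC^\theta_x$ by Schauder's estimates. Mollifying the equation at scale $s$ then gives $|v(x,t)-v(x,t')|\le C(s^\theta+|t-t'|s^{\theta-1})$, and one takes $s=|t-t'|$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\beta\in(\theta,1/3)$. For (i) take $\alpha=0$, and for (ii) take $\alpha>0$ with $10\alpha k\le\beta$. Define $s$ by $s^2=\sigma_0^{-3/2}\delta_1$, and let $\tilde e(t)=s^2e(st)$ on $[0,T/s]$. For large $a$ we have $T/s\le\lambda_0$, and $v_0=0$, $R_0=0$, $\tilde e$ satisfy \eqref{init1}--\eqref{init2}. If $\tilde v$ is the solution given by Proposition \ref{p:main}, then $v(x,t)=s^{-1}\tilde v(x,t/s)$ and the curve $X(t/s)$ have the required properties. The last assertion follows from Lemma \ref{l:one}.
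\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply the preceding proof, with $\alpha=0$, to the profiles
$$
e^{(n)}(t)=3-t/T-2^{-n}(t/T-1/2)_+^2,\qquad n\ge1 .
$$
One value of $a$ works for all $n$, and the solutions can be chosen to agree on $[0,T/2]$. They are distinct because their energies are.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Take $\theta<\theta_1<\beta<\theta'$ and $\alpha=0$, and choose $b,\eps$ so that $2\beta b+4\eps<2\theta'$ as well. Let $v_0$ be a standard spatial mollification of $U$ at scale $1/\lambda_0$, and let $R_0$ be $v_0\otimes v_0$ minus the mollification of $U\otimes U$. Then $\cE(v_0)=\PP\dv R_0$. By the commutator estimate of \cite{CET94}, with constants depending on $U$,
$$
\|\nabla v_0\|_0\lesssim\lambda_0^{1-\theta'},\qquad\|R_0\|_0+|e_U-e_{v_0}|\lesssim\lambda_0^{-2\theta'},\qquad|e_{v_0}'|\lesssim\lambda_0^{1-3\theta'} .
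$$
So \eqref{init1} holds for large $a$, with $C_N$ independent of $a$.

Extend $e_U$ by $e_U(T)$ for $t>T$. By the bounds above, $e_U$ varies by $\lesssim\lambda_0^{-2\theta'}$ on intervals of length $\lambda_0^{\theta'-1}$. Hence its average $\bar e(t)$ over $[t,t+\lambda_0^{\theta'-1}]$ is $C^1$, with $|\bar e-e_{v_0}|\lesssim\lambda_0^{-2\theta'}$ and $|\bar e'|\lesssim\lambda_0^{1-3\theta'}$. The profile
$$
e=\bar e+\sigma_0^{-3/2}\delta_1(2-t/T)
$$
satisfies \eqref{init2} for large $a$, and $e'<0$ if $e_U$ is non-increasing. As $a\to\infty$, the solutions given by Proposition \ref{p:main} converge to $U$ uniformly and remain bounded in $C^{\theta_1}(\T^3\times[0,T])$. By interpolation they converge in $C^\theta$.
\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{sec:prop}

Let $N_*=\lfloor\beta/(2\alpha)\rfloor\ge5000$, with $N_*=\infty$ if $\alpha=0$. The iteration rests on the following statement, proved in Section \ref{sec:step}.

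\begin{proposition}\label{p:step}
Let $a$ be large, $q\ge0$, $T\le\lambda_0$, and let $e\in C^1([0,T])$ satisfy $|e'|\le\delta_1A_0$. Let $v_q$ be a smooth velocity, $R_q$ a smooth symmetric matrix field, and $F_q$ a continuous matrix field, such that
\begin{gather}
\cE(v_q)=\PP\dv(R_q+F_q),\qquad\|F_q\|_1\le1,\label{h1}\\
\|v_q\|_0\le C_0+1,\qquad|\nabla v_q(x,t)|\le3\sum_{j\le q}A_j\one_{B(X_j(t),2r_j)}(x),\label{h2}\\
\|R_q\|_0\le\sigma_q^{-4}\delta_{q+1},\qquad\supp R_q(t)\subset B(X_q(t),r_q),\label{h3}\\
\sigma_q^{-2}\delta_{q+1}\le e-e_{v_q}\le\sigma_q^{-1}\delta_{q+1}.\label{h4}
\end{gather}
Let $G_q$ be a smooth matrix field with spatial frequencies at most $\lambda_q$ and $\|G_q\|_0\le\lambda_q^{-10}$.

Then there are a smooth velocity $v_{q+1}=v_q+\zeta_q+z_q+w_q$ and a smooth symmetric $R_{q+1}=O_{1/\lambda_{q+1}}(1)$ which satisfy \eqref{h3}--\eqref{h4} at stage $q+1$, and such that
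\begin{align}
\zeta_q&=O_{\ell_q}(\lambda_q^4\|G_q\|_0),\label{c1}\\
z_q&=O_{\ell_q}(\sigma_q^{-4}\delta_{q+1}^{1/2}),&\supp z_q(t)&\subset B(X_q(t),2r_q),\label{c2}\\
w_q&=O_{1/\lambda_{q+1}}(\sigma_q^{-1/4}\delta_{q+1}^{1/2}),&\supp w_q(t)&\subset B(X_{q+1}(t),r_{q+1}).\label{c3}
\end{align}
Moreover $\cE(v_{q+1})=\PP\dv(R_{q+1}+F_q-G_q+\Theta_q)$, where
\begin{gather}
\Theta_q=\zeta_q\otimes\zeta_q+(R_q-\varphi_q*R_q)+(v_q-\varphi_q*v_q)\odot(v_{q+1}-v_q)+\Theta_q^\circ,\label{c4}\\
\|\Theta_q^\circ\|_N\lesssim\lambda_q^{-31}+\lambda_q^{-\beta}\one_{q\ge J}\qquad\text{for every finite }N\le N_* .\label{c5}
\end{gather}
The construction is causal: for $t>0$, the restrictions of the new fields to $[0,t]$ depend only on the restrictions of $v_q,R_q,G_q,e$ to $[0,t]$.
\end{proposition}

\subsection*{The iteration with a given global error}
Let $G$ be a continuous matrix field with $\|G\|_{20}\le\lambda_0^{-30}$. Write $G=\sum_{q\ge0}G_q$, with $G_0=\phi_{1/\lambda_0}*G$ and $G_q=(\phi_{1/\lambda_q}-\phi_{1/\lambda_{q-1}})*G$ for $q\ge1$. Since $1/b\ge0.9$,
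\begin{equation}\label{Gq}
\|G_0\|_0\lesssim\lambda_0^{-30},\qquad\|G_q\|_0\lesssim\lambda_{q-1}^{-N}\|G\|_N\le\lambda_q^{-0.9N}\|G\|_N\quad(q\ge1).
\end{equation}
With $N=20$ this gives $\|G_q\|_0\le\lambda_q^{-10}$ and $\sum_q\|G_q\|_1\le1/2$.

We apply Proposition \ref{p:step} repeatedly, with $F_q=\sum_{j<q}(\Theta_j-G_j)$. Its hypotheses hold at $q=0$ by \eqref{init1}--\eqref{init2}. Suppose that they hold up to stage $q$. For $j\le q$, \eqref{c1}--\eqref{c3} give
\begin{equation}\label{incr}
v_{j+1}-v_j=O_{1/\lambda_{j+1}}(\delta_{j+1}^{1/2}),\quad\|\nabla\zeta_j\|_0\le\lambda_j^{-1},\quad\|\nabla z_j\|_0\le A_j,\quad\|\nabla w_j\|_0\le A_{j+1}.
\end{equation}
Summing these bounds and using the supports, we obtain \eqref{h2} at stage $q+1$.

We also obtain $\|v_j\|_N+\|R_j\|_N\lesssim\lambda_j^N$ for all $N$. By \eqref{moll}, the two middle terms of $\Theta_j$ in \eqref{c4} therefore have $C^N$ norm $\lesssim\sigma_j^{-L}\lambda_{j+1}^N$ for every $L$. So they obey the same bound \eqref{c5} as $\Theta_j^\circ$. By \eqref{c1} we have $\|\zeta_j\otimes\zeta_j\|_N\lesssim\lambda_j^{8+1.01N}\|G_j\|_0^2$. Hence \eqref{Gq} gives, for $N\ge20$,
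$$
\|\zeta_0\otimes\zeta_0\|_{20}\lesssim\lambda_0^{-31},\qquad\|\zeta_j\otimes\zeta_j\|_{N+1}\lesssim\lambda_j^{-6}\|G\|_N^2\quad(j\ge1).
$$
Since $\lambda_J^{-\beta}\le\lambda_0^{-31}$, it follows that $\sum_{j\le q}\|\Theta_j\|_{20}\lesssim\lambda_0^{-31}$. In particular $\|F_{q+1}\|_1\le1$, and the induction continues.

The same estimates show that $\Theta[G]:=\sum_q\Theta_q$ is continuous and satisfies
\begin{equation}\label{Theta}
\|\Theta[G]\|_{20}\le\lambda_0^{-30},\qquad\|\Theta[G]\|_{N+1}\le C(N,a)(1+\|G\|_N^2)\quad(20\le N<N_*).
\end{equation}
By \eqref{incr} and interpolation, $v_q$ converges uniformly to a field $v[G]$ which satisfies the bound in (i). By \eqref{h3} and \eqref{h4},
\begin{equation}\label{forced}
\cE(v[G])=\PP\dv(\Theta[G]-G),\qquad e_{v[G]}=e .
\end{equation}

\subsection*{Regularity off the curve}
Let $B_{20}=\lambda_0^{-30}$ and $B_{N+1}=C(N,a)(1+B_N^2)$. Let $\mathcal G$ be the set of continuous $G$ with $\|G\|_N\le B_N$ for every finite $N$ in $[20,N_*]$. By \eqref{Theta}, the map $\Theta$ sends $\mathcal G$ into itself.

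Let $G\in\mathcal G$. For such $N$ and $q\ge1$, \eqref{c1} and \eqref{Gq} give $\|\zeta_q\|_{\lfloor N/2\rfloor}\lesssim\lambda_q^{-3}B_N$. For $j\ge J$, both $z_j(t)$ and $w_j(t)$ are supported in $B(X(t),7r_j)$. Therefore, for $q\ge J$,
$$
v[G]=v_q+\sum_{j\ge q}\zeta_j\qquad\text{on the set }\{\dist(x,X(t))>7r_q\}.
$$
So the spatial derivatives of $v[G]$ of order at most $N_*/2$ are locally bounded off the graph of $X$, uniformly in $G\in\mathcal G$.

Suppose now that $\alpha>0$ and $x\ne X(t)$. Choose $q>J$ with $7r_q<\dist(x,X(t))\le7r_{q-1}$. Then
$$
|\nabla v[G](x,t)|\lesssim\lambda_q\le C(a)\,r_{q-1}^{-b/\alpha},
$$
which is the bound in (iii), again uniformly in $G$.

\subsection*{Closing the loop}
We use Tonelli's delay method, which requires no continuity of the map $\Theta$. For $h>0$ define $\mathcal D_hF(t)=0$ if $t\le h$, and $\mathcal D_hF(t)=\min\{1,t/h-1\}F(t-h)$ if $t\ge h$. The operator $\mathcal D_h$ preserves $\mathcal G$. Let $G^{(0)}=0$ and $G^{(n+1)}=\mathcal D_h\Theta[G^{(n)}]$. By causality and induction, $G^{(n+1)}=G^{(n)}$ on $[0,(n+1)h]\cap[0,T]$. After finitely many steps we thus reach $G^h\in\mathcal G$ with $G^h=\mathcal D_h\Theta[G^h]$.

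The fields $\Theta[G^h]$ are uniformly bounded. Hence $\Theta[G^h]-G^h\to0$ in the sense of distributions as $h\to0$, as one sees by moving the time shift onto the test function. The fields $v[G^h]$ are bounded in $L^\infty_tC^\theta_x$, and by \eqref{forced} their time derivatives are bounded in $L^\infty_tH^{-1}_x$. So they converge uniformly along a sequence $h\to0$.

The limit $v$ is a weak solution of \eqref{E} with $e_v=e$, and it inherits all the uniform bounds above. This gives (i) and (iii). If $10\alpha k\le\beta$, then $k+1\le N_*/2$. Interpolating between the continuity of $v$ and the local bounds of order $k+1$, we obtain (ii).

Finally, for profiles which agree on $[0,t_1]$, the fields $G^h$ and $v[G^h]$ agree on $[0,t_1]$ by causality. A diagonal argument provides one sequence $h\to0$ for countably many profiles. \qed

\section{Proof of Proposition \ref{p:step}}\label{sec:step}

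We drop the index $q$ from $\sigma,\ell,\tau,d,\rho,\varphi,\eta,\Pi$, we write $O$ for $O_\ell$, and we set $\bar\delta=\sigma^{-4}\delta_{q+1}$. If $q<J$, then $r_q=r_{q+1}=1$ and the support claims for $z_q$ and $R_{q+1}$ are empty, so Lemma \ref{l:sing}(ii) is available whenever we need it. Let
$$
u=\varphi*v_q,\qquad D_t=\partial_t+u\cdot\nabla,\qquad\omega(x,t)=\sum_{j\le q}A_j\one_{B(X_j(t),3r_j)}(x)\lesssim A_q .
$$
By \eqref{moll} and \eqref{h2},
\begin{equation}\label{u}
u=O(1),\qquad\|v_q-u\|_0\lesssim\delta_q^{1/2},\qquad|\nabla^{N+1}u|\lesssim\ell^{-N}\omega .
\end{equation}

\subsection*{The scanning balls}
Fix $\chi\in C_c^\infty((-3,3))$ with $\chi=1$ on $[-1,1]$ and $\sum_{i\in\Z}\chi(t-4i)^2=1$. Let $y_i=0$ for even $i$ and $y_i=(2,0,0)$ for odd $i$. Define, by periodic extension in $x$,
$$
g_i(x,t)=\chi\Big(\frac t\tau-4i\Big)\,\vartheta\Big(\frac{x-X_{q+1}(t)}{d}-y_i\Big),\qquad g^2=\sum_ig_i^2,\qquad K=\frac\sigma\tau\,g^2 .
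$$
The functions $g_i$ have disjoint space-time supports, and at each time at most two of them are non-zero. They vanish outside $B(X_{q+1}(t),3d)$. The integral $\int_{\T^3}g^2\,dx=d^3\int\vartheta^2$ does not depend on time. By \eqref{radii} and the identity $\ell/\tau=\sigma^2\delta_q^{1/2}$,
\begin{equation}\label{K}
g_i=O(1),\qquad K=O(\sigma/\tau),\qquad\nabla K=O(\sigma^2/\tau),\qquad\sigma^2/\tau\le\ell^{-1}.
\end{equation}

\begin{lemma}\label{l:scan}
Let $j\le q$ and let $y:[s,s+10\tau_j]\to\T^3$ be a trajectory of $u$ with $y(s)\in B(X_j(s),3r_j)$. Then
$$
\int_s^{s+10\tau_j}K(y(t),t)\,dt\ge1 .
$$
\end{lemma}
\begin{proof}
Lift $y$ to $\R^3$ so that $|y(s)-X_j(s)|\le3r_j$. By \eqref{speed} and \eqref{radii}, $y-X_j$ moves by at most $\rho_j\le d_j/10$ on the whole interval. Every subinterval of length $\tau_j$ contains a time $s'$ at which $r_j\gamma_j(s'/\tau_j)$ is within $r_j/(100m_j)=d_j/10$ of $y(s)-X_j(s)$. At such a time,
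$$
|y(s')-X_{j+1}(s')|\le d_j/5 .
$$
Suppose that $j=q$. The interval contains $[(4i-1)\tau,(4i+1)\tau]$ for some even $i$, and we choose $s'$ in the first half of this subinterval. On $[s',s'+\tau/\sigma]$ the difference $y-X_{q+1}$ moves by at most $2\sigma^{-1/2}\le d/10$, by \eqref{speed}. So $K(y(t),t)=\sigma/\tau$ there, which proves the claim.

If $j<q$, choose $s'\le s+\tau_j$. Since $d_j\le r_{j+1}$ and $\tau_j+10\tau_{j+1}\le10\tau_j$, the claim for $j$ follows from the claim for $j+1$.
\end{proof}

\subsection*{Integration along trajectories}
Let $\Xi_{s,t}(x)$ be the position at time $s$ of the trajectory of $u$ which is at $x$ at time $t$. For $Z\in C_c^\infty((-1,1))$ define
$$
I(s,t,x)=\int_s^tK(\Xi_{s',t}(x),s')\,ds',\qquad\cJ_ZF(x,t)=\int_0^tZ(I(s,t,x))\,F(\Xi_{s,t}(x),s)\,ds .
$$
Differentiating along a trajectory, we find
\begin{equation}\label{DJ}
D_t\cJ_ZF=Z(0)F+K\cJ_{Z'}F .
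\end{equation}
Thus $\cJ_Z$ inverts $D_t$ when $Z(0)=1$, up to a term supported in the scanning balls. We write
$$
|F|_N=\sum_{n\le N}\ell^n|\nabla^nF|,\qquad[F]_N(t)=\big\||F|_N(\cdot,t)\big\|_{L^2(\T^3)} .
$$

\begin{lemma}\label{l:J}
Let $F$ be smooth. The following holds, with constants depending also on $Z$.
\begin{enumerate}[label=(\roman*)]
\item If $F=O(A)$ and $\supp F(t)\subset B(X_q(t),r)$ for all $t$, where $r\le3r_q$, then $\cJ_ZF=O(\tau A)$ and $\supp\cJ_ZF(t)\subset B(X_q(t),r+\rho)$.
\item $[\cJ_ZF]_N(t)\lesssim\sup_s[F]_N(s)$.
\item If $|F|_N\le\omega f$ pointwise, then
$$
[\cJ_ZF]_N(t)\lesssim\sum_{j\le q}A_j\int_{(t-10\tau_j)_+}^t\|f(s)\|_{L^2}\,ds .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $(s,t,x)$ with $I(s,t,x)<1$. By Lemma \ref{l:scan}, for $s'\in[s,t]$ and $j\le q$,
\begin{equation}\label{memory}
\Xi_{s',t}(x)\in B(X_j(s'),3r_j)\quad\Longrightarrow\quad t-s'<10\tau_j .
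\end{equation}
Taking $j=0$ gives $t-s<10\tau_0\le1$. Moreover,
\begin{equation}\label{strain}
\omega(\Xi_{s',t}(x),s')\le\sum_{j\le q}A_j\one_{\{t-s'<10\tau_j\}},
\end{equation}
and the integral in $s'$ of the right-hand side is at most $10\sum_j\sigma_j^{-3}\le1$.

Differentiate the equation of the flow $N$ times in $x$ and use \eqref{u}. Gr\"onwall's lemma along this one trajectory, together with induction on $N$, gives $|\nabla^N\Xi_{s',t}(x)|\lesssim\ell^{1-N}$ for $N\ge1$ and $s'\in[s,t]$. By the chain rule, \eqref{K} and $t-s\le1$, it follows that $|\nabla^NI(s,t,x)|\lesssim\ell^{-N}$ for $N\ge1$. Since $Z$ and its derivatives vanish on $[1,\infty)$, we conclude that
$$
|\cJ_ZF|_N(x,t)\lesssim\int_0^t\one_{\{I(s,t,x)<1\}}\,|F|_N(\Xi_{s,t}(x),s)\,ds .
$$
In case (i), only times with $t-s<10\tau$ contribute, by \eqref{memory}. During such a time a trajectory moves by at most $\rho$ relative to $X_q$, by \eqref{speed}. This proves (i). Statements (ii) and (iii) follow from Minkowski's inequality and the fact that $\Xi_{s,t}$ preserves volume, using $t-s\le1$ and \eqref{strain} respectively.
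\end{proof}

From now on we fix one $Z$ with $Z(0)=1$, and write $\cJ,\cJ',\cJ''$ for $\cJ_Z,\cJ_{Z'},\cJ_{Z''}$.

\subsection*{The linearised operator}
Let $\cL z=\partial_tz+\PP\dv(u\odot z)$. To a matrix field $M$, not necessarily symmetric, we associate
\begin{gather*}
\pi=\Delta^{-1}\dv\dv M,\qquad\Psi_{il}=\Delta^{-1}\big(\partial_l(\dv M)_i-\partial_i(\dv M)_l\big),\\
(\cY M)_{il}=-M_{ik}\partial_ku_l+\pi\,\partial_iu_l+\Psi_{kl}\partial_ku_i .
\end{gather*}
The field $z=\PP\dv M$ equals both $\dv M-\nabla\pi$ and $\dv\Psi$. We claim that
\begin{equation}\label{lin}
\cL(\PP\dv M)=\PP\dv(D_tM+\cY M).
\end{equation}
Indeed, $\cL z=\PP(D_t\dv M-u\cdot\nabla\nabla\pi+z\cdot\nabla u)$. Since $\dv u=0$ and $\Psi$ is antisymmetric,
\begin{align*}
D_t(\dv M)_i&=\partial_l(D_tM_{il}-M_{ik}\partial_ku_l),\\
-u\cdot\nabla\partial_i\pi&=\partial_l(\pi\,\partial_iu_l)-\partial_i(u\cdot\nabla\pi),\\
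z\cdot\nabla u_i&=\partial_l(\Psi_{kl}\partial_ku_i),
\end{align*}
and \eqref{lin} follows. Every term of $\cY M$ has $\nabla u$ as a factor, so by \eqref{u}
\begin{equation}\label{Y}
|\cY M|_N\lesssim\omega\,(|M|_N+|\pi|_N+|\Psi|_N).
\end{equation}

\subsection*{The global corrector}
We solve the linear equation
\begin{equation}\label{volterra}
M=-\cJ(G_q+\cY M).
\end{equation}
By \eqref{Y}, Lemma \ref{l:J}(iii) and the $L^2$ boundedness of the Riesz transforms,
\begin{equation}\label{JY}
[\cJ\cY M]_N(t)+[\cJ'\cY M]_N(t)\le C(N)\sum_{j\le q}A_j\int_{(t-10\tau_j)_+}^t[M]_N(s)\,ds .
\end{equation}
Equip $C^0([0,T];H^N)$ with the norm $\sup_te^{-\nu t}[M]_N(t)$. The operator $\cJ\cY$ then has norm at most
$$
C(N)\sum_{j\ge0}\min\{10\sigma_j^{-3},\,\lambda_j/\nu\}.
$$
If $a$ is large in terms of $N$, this is at most $1/2$ with $\nu=0$. The remaining values of $a$ lie in a compact subset of $(1,\infty)$ which depends on $N$. For them the bound is at most $1/2$ for some $\nu=\nu(N)$, and $e^{\nu T}\le e^{\nu a}$ is bounded in terms of $N$.

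In both cases \eqref{volterra} has a unique solution, given by a Neumann series. By Lemma \ref{l:J}(ii) and Bernstein's inequality, it satisfies $[M]_N\lesssim\|G_q\|_0$ for every $N$. Set
$$
\zeta=\PP\dv M,\qquad S^\flat=-K\cJ'(G_q+\cY M).
$$
From \eqref{DJ} and \eqref{lin},
\begin{equation}\label{Lzeta}
\cL\zeta=\PP\dv(S^\flat-G_q).
\end{equation}
The embedding $H^2\subset L^\infty$, together with \eqref{K} and \eqref{JY}, shows that $\zeta$ and $S^\flat$ are $O(\ell^{-3}\|G_q\|_0)$. As $\ell^{-3}\le\lambda_q^4$, this proves \eqref{c1} for $\zeta_q=\zeta$. In particular,
\begin{equation}\label{zeta}
\zeta=O(\lambda_q^{-6}),\qquad S^\flat=O(\lambda_q^{-6}).
\end{equation}

\subsection*{The local corrector}
Starting from $R^0=\varphi*R_q$ and $y^0=\zeta$, define recursively
\begin{gather*}
M^n=-\cJ R^n,\qquad\tilde M^n=-\cJ'R^n,\qquad z^n=\PP\dv\Pi M^n,\qquad y^{n+1}=y^n+z^n,\\
Y^n=\cY(\Pi M^n)+\eta*(u\cdot\nabla M^n)-u\cdot\nabla(\eta*M^n),\\
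Q^n=y^{n+1}\otimes y^{n+1}-y^n\otimes y^n,\qquad R^{n+1}=\Pi\cR\dv Y^n+Q^n .
\end{gather*}
The fields $R^n$, $M^n$ and $\tilde M^n$ are symmetric. By \eqref{DJ} we have $D_tM^n=-R^n+K\tilde M^n$. So \eqref{lin} gives $\cL z^n=\PP\dv\big(\Pi(-R^n+K\tilde M^n)+Y^n\big)$, that is,
\begin{equation}\label{Lzn}
\cL z^n+\PP\dv Q^n=\PP\dv\Big(R^{n+1}-R^n+K\tilde M^n+\eta*\big(R^n-K\tilde M^n+\cR\dv Y^n\big)\Big).
\end{equation}

We claim that, for $n\le\log\lambda_q$, the field $R^n(t)$ is supported in $B(X_q(t),r_q+(3n+1)\rho)$, and that
\begin{equation}\label{newton}
\begin{gathered}
R^n=O(\sigma^{-n}\bar\delta),\qquad M^n,\ \tilde M^n,\ \cJ''R^n=O(\tau\sigma^{-n}\bar\delta),\\
z^n=O(\sigma^{-n-1}\bar\delta\,\delta_q^{-1/2}),\qquad\cR\dv Y^n=O(\sigma^{-n-1}\bar\delta),
\end{gathered}
\end{equation}
with constants which for the moment depend on $n$. Note that $(3n+1)\rho\le4d\le r_q$.

The claims on $R^0$ follow from \eqref{moll} and \eqref{h3}. Assume them for $R^n$. Lemma \ref{l:J}(i) gives the bounds on $M^n$, $\tilde M^n$ and $\cJ''R^n$. The bound on $z^n$ follows from Lemma \ref{l:sing}(i), since $\tau/\ell=\sigma^{-2}\delta_q^{-1/2}$. In the last two terms of $Y^n$ we write $u\cdot\nabla M^n$ in divergence form and put one derivative on $\eta$. Together with \eqref{Y} and Lemma \ref{l:sing}(i), this gives
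$$
Y^n=O\big((\sigma A_q+\rho^{-1})\,\tau\sigma^{-n}\bar\delta\big)=O(\sigma^{-n-2}\bar\delta),
$$
and hence the bound on $\cR\dv Y^n$. Next, $y^{n+1}$ and $y^n$ are $O(\delta_q^{1/2})$, by \eqref{zeta} and $\bar\delta\le\delta_q$. So $Q^n=O(\sigma^{-n-1}\bar\delta)$, and $R^{n+1}$ satisfies the required bound.

As for the supports, each of the three steps
$$
R^n\mapsto M^n,\qquad M^n\mapsto(z^n,Y^n),\qquad Y^n\mapsto\Pi\cR\dv Y^n
$$
enlarges the radius by at most $\rho$, by Lemmas \ref{l:J}(i) and \ref{l:sing}(ii). For the second step we use $z^n=\dv\Pi\Psi$, with $\Psi$ associated to $M^n$, and the fact that $\Pi$ commutes with the maps $M\mapsto\pi,\Psi$. Also $\supp Q^n\subset\supp z^n$. This proves the claim.

Let $C(N,n)$ be the largest of the constants in \eqref{newton} for $N$ derivatives. Let $n_*$ be the largest integer not exceeding $\log\lambda_q$ such that $C(N,n)\le\sigma^{1/2}$ for all $N,n\le n_*$. It depends only on $\lambda_q$ and tends to infinity with $\lambda_q$, and $n_*\ge1$ for large $a$. Distinguishing the cases $N\le n_*$ and $N>n_*$, we see that
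$$
\sum_{n\le n_*}C(N,n)\sigma^{-n}\le1+\sum_{n\le N}C(N,n).
$$
So the bounds \eqref{newton} can be summed over $n\le n_*$, with constants independent of $n_*$. Furthermore,
\begin{equation}\label{Rstar}
\|R^{n_*}\|_N\lesssim\lambda_q^{-31}\qquad\text{for every }N .
\end{equation}
Indeed, if $\lambda_q$ is large in terms of $N$, then $n_*\ge N$ and $\sigma^{1/2-n_*}\ell^{-N}\le\lambda_q^{-31}$. Otherwise $\lambda_q$ and $n_*$ are bounded in terms of $N$.

Define
$$
z=\sum_{n<n_*}z^n,\qquad H_1=\sum_{n<n_*}\big(R^n-K\tilde M^n+\cR\dv Y^n\big),
$$
and let $S$ be the traceless part of $\frac\sigma\tau\sum_{n<n_*}\tilde M^n$. By \eqref{DJ} we have $D_t\tilde M^n=-Z'(0)R^n-K\cJ''R^n$. Therefore
\begin{equation}\label{zS}
z=O(\sigma^{-1}\bar\delta\,\delta_q^{-1/2}),\qquad H_1,\,S=O(\sigma\bar\delta),\qquad D_tS=O(\sigma^2\bar\delta/\tau).
\end{equation}
This and the support bounds prove \eqref{c2} for $z_q=z$.

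Let $\bar v=v_q+\zeta+z$. We add \eqref{h1}, \eqref{Lzeta} and the identities \eqref{Lzn} for $n<n_*$. Since $\PP\dv$ annihilates scalar multiples of $\Id$, the result is
\begin{equation}\label{Ebar}
\begin{split}
\cE(\bar v)=\PP\dv\Big(&g^2S+S^\flat+F_q-G_q+\zeta\otimes\zeta+(R_q-\varphi*R_q)\\
&+(v_q-u)\odot(\zeta+z)+R^{n_*}+\eta*H_1\Big).
\end{split}
\end{equation}
The terms $g^2S$ and $S^\flat$ are supported in the scanning balls, and it remains to cancel them.

\subsection*{The oscillations}
We first choose their energy. Integrating by parts gives $|\int v_q\cdot z|\lesssim A_q\tau\bar\delta=\sigma^{-3}\bar\delta$. With \eqref{zeta} and \eqref{zS}, this implies $|e_{\bar v}-e_{v_q}|\lesssim\sigma^{-3}\delta_{q+1}$.

All the matrices in \eqref{Ebar} other than $F_q$ are bounded by a constant times $\delta_{q+1}$. Moreover $\|F_q\|_1\le1$, $\|\bar v\|_0\lesssim1$ and $\|\nabla\bar v\|_0\lesssim A_q$. Testing \eqref{Ebar} with $\bar v$, we thus get $|e_{\bar v}'|\lesssim\delta_{q+1}A_q$. Define $c(t)$ by
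\begin{equation}\label{defc}
\frac32\,c(t)\int_{\T^3}g^2\,dx=e(t)-e_{\bar v}(t)-\sigma_{q+1}^{-3/2}\delta_{q+2}.
\end{equation}
By \eqref{h4} and \eqref{gain}, the right-hand side lies between $\frac12\sigma^{-2}\delta_{q+1}$ and $2\sigma^{-1}\delta_{q+1}$. Using \eqref{radii} and $|e'|\le\delta_{q+1}A_q$, we obtain
\begin{equation}\label{c}
\sigma^{-2}\delta_{q+1}\lesssim c\lesssim\sigma^{-1/2}\delta_{q+1},\qquad|c'|\lesssim c/\tau .
\end{equation}

Let $\bar u=u+\zeta+z$ and $\bar D_t=\partial_t+\bar u\cdot\nabla$. We have $\bar u=O(1)$, $\nabla\bar u=O(A_q)$ and $\zeta+z=O(\ell A_q)$. From \eqref{zS}, \eqref{c}, \eqref{speed} and \eqref{radii},
$$
S/c=O(\sigma^{-1}),\qquad\bar D_t(S/c)=O(1/\tau),\qquad\bar D_tg_i=O(\sigma/\tau).
$$
On the interval $[(4i-3)\tau,(4i+3)\tau]\cap[0,T]$, let $\Phi_i$ solve $\bar D_t\Phi_i=0$, with $\Phi_i(x,t)=x$ at the left endpoint. Since $\tau A_q=\sigma^{-3}$, the usual transport estimates give
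$$
\nabla\Phi_i-\Id=O(\sigma^{-3}),\qquad\bar D_t\nabla\Phi_i=O(A_q),\qquad\det\nabla\Phi_i=1 .
$$
For large $a$ we can therefore define
$$
a_{i\xi}=g_i\,c^{1/2}\,\Gamma_\xi\big(\nabla\Phi_i(\Id-S/c)\nabla\Phi_i^T\big),\qquad b_{i\xi}=(\nabla\Phi_i)^{-1}\xi .
$$
By the preceding bounds and Lemma \ref{l:mikado},
\begin{equation}\label{a}
a_{i\xi}=O(\sigma^{-1/4}\delta_{q+1}^{1/2}),\qquad\bar D_ta_{i\xi}=O(\sigma\delta_{q+1}^{1/2}/\tau),\qquad\sum_{i,\xi}a_{i\xi}^2\,b_{i\xi}\otimes b_{i\xi}=g^2(c\Id-S).
\end{equation}
With $\mu=\lceil\lambda_{q+1}\rceil$, set
$$
w=\frac1\mu\curl\sum_{i,\xi}a_{i\xi}\nabla\Phi_i^TV_\xi(\mu\Phi_i),\qquad v_{q+1}=\bar v+w .
$$
Since $\Phi_i$ preserves volume, $w=w_o+w_c$, where
$$
w_o=\sum_{i,\xi}a_{i\xi}b_{i\xi}\psi_\xi(\mu\Phi_i),\qquad w_c=\frac1\mu\sum_{i,\xi}\nabla a_{i\xi}\times\big(\nabla\Phi_i^TV_\xi(\mu\Phi_i)\big).
$$
We have $\mu\ell\ge\sigma^9$ by \eqref{gain}. So $w_c=O_{1/\mu}(\delta_{q+1}^{1/2}/(\mu\ell))$, and \eqref{c3} holds for $w_q=w$. The summands of $w_o$ have disjoint supports, and hence
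\begin{equation}\label{ww}
w_o\otimes w_o=g^2(c\Id-S)+\sum_{i,\xi}a_{i\xi}^2\,b_{i\xi}\otimes b_{i\xi}\,(\psi_\xi^2-1)(\mu\Phi_i).
\end{equation}

\subsection*{The new stress}
Let
$$
f=\partial_tw+\dv\big(\bar u\odot w+w\otimes w+g^2(S-c\Id)+S^\flat\big),
$$
and define
$$
H_2=\cR f,\qquad R_{q+1}=\Pi H_2,\qquad\Theta_q^\circ=R^{n_*}+\eta*(H_1+H_2).
$$
The field $f$ has zero mean, so $\PP f=\PP\dv(R_{q+1}+\eta*H_2)$. Together with \eqref{Ebar}, this gives the equation for $v_{q+1}$, with $\Theta_q$ as in \eqref{c4}. Since $f(t)$ is supported in $B(X_{q+1}(t),3d)$, Lemma \ref{l:sing}(ii) shows that $R_{q+1}(t)$ is supported in $B(X_{q+1}(t),r_{q+1})$.

To estimate $H_2$ we use the following bound. If $\psi\in C^\infty(\T^3)$ is a fixed function with zero mean and $F=O(A)$, then
\begin{equation}\label{phase}
\cR\big(F\,\psi(\mu\Phi_i)\big)=O_{1/\mu}(\sigma A/\mu).
\end{equation}
To see this, write $\psi=\dv\psi^1$ with $\psi^1$ smooth and of zero mean, so that
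$$
\psi(\mu\Phi_i)=\mu^{-1}\big((\nabla\Phi_i)^{-1}\big)_{lk}\,\partial_l\big[\psi^1_k(\mu\Phi_i)\big].
$$
Thus $F\psi(\mu\Phi_i)$ is the divergence of a field which is $O_{1/\mu}(A/\mu)$, plus terms of the original form with amplitude $O(A/(\mu\ell))$. As $\mu\ell\ge\sigma^9$, a fixed number of repetitions makes the last amplitudes $O(A/\mu)$. Then \eqref{phase} follows from Lemma \ref{l:sing}(i).

We have $b_{i\xi}\cdot\nabla[\psi_\xi(\mu\Phi_i)]=0$. So \eqref{ww} gives
\begin{align*}
f={}&\bar D_tw+w\cdot\nabla\bar u+\sum_{i,\xi}\dv\big(a_{i\xi}^2\,b_{i\xi}\otimes b_{i\xi}\big)\,(\psi_\xi^2-1)(\mu\Phi_i)\\
&+\dv\big(w_o\otimes w_c+w_c\otimes w+S^\flat\big).
\end{align*}
Recall that $\bar D_t\Phi_i=0$, and that $\delta_{q+1}/\ell\le\sigma\delta_{q+1}^{1/2}A_q$. By \eqref{a}, the first line is therefore a sum of terms as in \eqref{phase}, with $A=\sigma\delta_{q+1}^{1/2}/\tau=\sigma^4\delta_{q+1}^{1/2}A_q$. The matrix in the second line is $O_{1/\mu}(\delta_{q+1}/(\mu\ell)+\lambda_q^{-6})$. By \eqref{phase}, Lemma \ref{l:sing}(i) and \eqref{gain}, we conclude that
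$$
H_2=O_{1/\mu}\big(\sigma^5\delta_{q+1}^{1/2}A_q/\lambda_{q+1}\big)=O_{1/\mu}(\sigma^{-5}\delta_{q+2}).
$$
Since $\sigma_{q+1}^4\le\sigma^{4.4}$, this proves \eqref{h3} at stage $q+1$ for large $a$. It also proves $R_{q+1}=O_{1/\lambda_{q+1}}(1)$.

The term $\eta*(H_1+H_2)$ vanishes if $q<J$. If $q\ge J$ and $N\le N_*$, then $N\alpha b\le0.55\beta$, so by \eqref{radii}
$$
\|\eta*(H_1+H_2)\|_N\lesssim\delta_{q+1}\rho^{-N}\lesssim\lambda_q^{-\beta}.
$$
With \eqref{Rstar}, this proves \eqref{c5}.

\subsection*{The energy}
Moving the curl in $w$ onto $\bar v$ gives $|\int\bar v\cdot w|\lesssim A_q\delta_{q+1}^{1/2}/\mu$. Next we take the trace of \eqref{ww}. The matrix $S$ is traceless, and one integration by parts, as in the proof of \eqref{phase}, bounds the integral of the oscillating sum by $C\delta_{q+1}/(\mu\ell)$. The terms containing $w_c$ obey the same bound. Hence
$$
\Big|e_{v_{q+1}}-e_{\bar v}-\frac32\,c\int_{\T^3}g^2\,dx\Big|\lesssim\sigma\delta_{q+1}^{1/2}A_q/\lambda_{q+1}\le\sigma^{-9}\delta_{q+2}.
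$$
In view of \eqref{defc}, this gives \eqref{h4} at stage $q+1$.

Finally, every operation above either acts at a fixed time or solves an equation forward in time, and the integer $n_*$ does not depend on the fields. The construction is therefore causal. \qed

\end{document}
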